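\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Stability of the Nonweiler waverider]{Global stability of the Nonweiler waverider in supersonic flow of a polytropic gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study three-dimensional steady potential flow of a polytropic gas past a Nonweiler (caret) wing. Each design flow determines two explicit anhedral angles $\beta_s<\beta_d$. Between them the waverider is globally stable: every small perturbation of the wing and of the incoming stream produces a flow with a single shock, attached to both leading edges from the apex to infinity. The perturbation need not be conical, symmetric or decaying, and the flow is locally unique. Outside this range the single-shock structure fails. Above $\beta_d$, an arbitrarily small displacement of the ridge leaves no attached conical flow near the design flow. Below $\beta_s$, a slightly deeper wing has no nearby flow of the regular single-shock pattern. The main tool is a Morawetz-type multiplier on a hyperbolic triangle, which is coercive when the shock is weak in the planes normal to the leading edges.
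\end{abstract}
\maketitle

\section{Introduction and main results}\label{s1}

Nonweiler's caret wing \cite{No} is cut out of the uniform flow behind a plane oblique shock. Its two faces are stream surfaces, and its leading edges lie in the shock. This exact solution is the prototype of all waveriders, but it requires one precise shape, incidence and Mach number. The basic question is what remains of it when these conditions hold only approximately. K\"uchemann \cite[p.~304]{Ku} proposed three patterns for the cross section of the flow: (a) a branched system with inner shocks for a wing deeper than the design wing, (b) the plane shock at design, and (c) a single bulging shock for a shallower wing. Squire \cite{Sq} stressed that the design shock can be weak or strong when viewed normal to a leading edge, and that the off-design behaviour in the strong case was not well understood.

Han, Long and Yuan \cite{HLY} recently constructed conical flows past such wings for the Chaplygin gas, building on \cite{LY}. For that gas, shocks are characteristic and their positions are known in advance. The occurrence of K\"uchemann's patterns for a polytropic gas was left open in \cite[\S4.1]{HLY}. In a polytropic gas the shock is a free boundary. Conical flows past a flat delta wing were constructed by Chen and Yi \cite{CY}. Non-conical flows with attached shocks are known locally near a smooth leading edge \cite{C92}, near the tip of an almost circular cone \cite{C01}, and globally in the setting of a circular cone \cite{LWY}. For transonic flow past a three-dimensional wedge, where the downstream equation is elliptic, weak shocks are stable \cite{CCX} and strong ones are not \cite{LXY}. A shock meeting a wall at a right angle was treated for short times, by an extension method, in \cite{FHXX}.

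For a curved caret wing the downstream equation is hyperbolic. It is posed in a pyramid with three edges, and one face is free and meets the other two obliquely. We know of no earlier existence theorem for this problem, even locally near the apex. We solve it globally near the design flow, in an explicit range of anhedral angles, and we show what fails on either side of that range.

Let us describe the problem. Fix $\gamma>1$. The potential $\Phi$ satisfies
\begin{equation}\label{pot}
\dv(\rho\nabla\Phi)=0,\qquad c^2=\rho^{\gamma-1}=1-\tfrac{\gamma-1}2|\nabla\Phi|^2 .
\end{equation}
On a shock with upstream potential $\Phi^-$,
\begin{equation}\label{RH}
\Phi=\Phi^-,\quad H(\nabla\Phi^-,\nabla\Phi)=0,\qquad
H(\bm v^-,\bm v)\doteq\big(\rho(\bm v)\bm v-\rho(\bm v^-)\bm v^-\big)\cdot(\bm v^--\bm v),
\end{equation}
and the density must increase.

The \emph{design flow} is any plane shock with supersonic downstream state. We write the downstream velocity as $\bar{\bm v}=q\bm e_3$, with Mach number $M>1$. The shock is $\{\bm n\cdot x=0\}$ with $\bm n=(\cos\chi,0,\sin\chi)$ and $0<\chi<\pi/2$. The upstream velocity is $\bar{\bm v}^-=\bar{\bm v}+\Lambda\bm n$ with $\Lambda>0$. The entropy condition gives $M\sin\chi<1$, so that
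\[
m\doteq\sqrt{M^2-1}\,\tan\chi\in(0,1),\qquad \nu\doteq\bar\rho^-/\bar\rho\in(0,1).
\]
For any anhedral angles $\beta_\pm\in(0,\pi/2)$, the pyramid
\[
\cP\doteq\{x:\ \bm n\cdot x>0,\ \ x_1\cos\beta_\pm\pm x_2\sin\beta_\pm<0\}
\]
is the shock layer of a Nonweiler wing $\mathcal W$. The wing consists of the two faces through the \emph{ridge} $\R_+\bm e_3$, and the other two edges of $\cP$ are its \emph{leading edges}. Define $\beta_s<\beta_d$ in $(0,\pi/2)$ by
\begin{equation}\label{crit}
\tan^2\beta_s=\frac{m^2}{1-m^2},\qquad \tan^2\beta_d=\frac{m^2+\nu}{1-m^2}.
\end{equation}
In the plane normal to a leading edge, the flow behind the shock is supersonic if $\beta<\beta_s$ and subsonic if $\beta>\beta_s$. The shock in that plane is weak if $\beta<\beta_d$ and strong if $\beta>\beta_d$; see Appendix \ref{app}.

Fix an open convex cone $\mathcal C\supset\overline\cP\setminus\{0\}$. The \emph{data} are a smooth map $\Psi:\mathcal C\to\R^3$, which deforms the wing, and a smooth solution $\Phi^-$ of \eqref{pot} in $\mathcal C$, such that
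\begin{equation}\label{data}
|x|^{j-1}\Big(|\nabla^j(\Psi-\mathrm{id})|+|\nabla^j(\Phi^--\bar{\bm v}^-\!\cdot x)|\Big)\le\varepsilon\qquad(0\le j\le20).
\end{equation}
We call the data \emph{conical} if $\Psi$ and $\Phi^-$ are homogeneous of degree one.

\medskip
\begin{center}\fbox{\parbox{0.88\linewidth}{\textbf{Problem A.} Find a shock spanning the two leading edges of the wing $\Psi(\mathcal W)$, and a solution $\Phi$ of \eqref{pot} in the layer between the shock and the wing. The solution must satisfy the slip condition on the wing, and \eqref{RH} and the entropy condition on the shock.}}\end{center}
\medskip

\begin{theorem}\label{main}
Let $\beta_s<\beta_\pm<\beta_d$. There are $\varepsilon_0,\alpha,C>0$ such that Problem A has a global solution whenever \eqref{data} holds with $\varepsilon\le\varepsilon_0$. Away from the apex, the potential and the shock are $C^{1,\alpha}$ up to the ridge and the leading edges, and $C^2$ elsewhere. Moreover,
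\[
|\nabla\Phi-\bar{\bm v}|\le C\varepsilon\quad\text{in the whole layer}.
\]
The solution is unique in a fixed neighbourhood of the design flow, specified in Theorem \ref{thmB}. It has the following properties.
\begin{itemize}
\item[(i)] If the data are conical, so is the flow.
\item[(ii)] Suppose that the rescaled data $\tau^{-1}\Psi(\tau\,\cdot)$, $\tau^{-1}\Phi^-(\tau\,\cdot)$ converge locally uniformly to conical data as $\tau\to0$, or as $\tau\to\infty$. Then the rescaled shock and potential converge locally in $C^1$ to those of the corresponding conical flow. If the data are conical for $|x|\ge1$, the convergence at infinity has an algebraic rate.
\end{itemize}
\end{theorem}

For the second theorem let $\beta_\pm=\beta$, and keep the design incoming flow. Let $\mathcal W_b$ be the caret wing with the same leading edges as $\mathcal W$ and with ridge $\R_+(b,0,1)$. It is deeper than the design wing if $b>0$ and shallower if $b<0$. A conical solution is \emph{$\eta$-close} if it is $C^1$ up to the boundary, apart from the apex, and $|\nabla\Phi-\bar{\bm v}|\le\eta$.

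\begin{theorem}\label{off}
For each $\beta\ne\beta_s,\beta_d$ there is $\eta>0$ such that the following holds for $0<|b|\le\eta$.
\begin{itemize}
\item[(i)] If $\beta>\beta_d$, Problem A for $\mathcal W_b$ has no $\eta$-close conical solution that is $C^2$ away from the ridge and the leading edges.
\item[(ii)] If $\beta_s<\beta<\beta_d$, the shock of Theorem \ref{main} lies, between the leading edges, strictly upstream of the design shock when $b<0$ and strictly downstream of it when $b>0$.
\item[(iii)] If $\beta<\beta_s$ and $b>0$, there is no $\eta$-close symmetric conical solution of the regular pattern. This is the pattern that is uniform from each leading edge up to the Mach cone of that uniform state, and conically subsonic in between.
\end{itemize}
\end{theorem}

\begin{remark}
Theorem \ref{main} allows simultaneous changes of incidence, yaw, Mach number, sweep and anhedral, as well as camber, curved leading edges and a non-uniform stream. There is no restriction on the strength of the design shock. For example, take $\gamma=1.4$, $\nu=1/2$ and $\chi=12^\circ$, which is flight at about Mach $3.7$ and $11^\circ$ incidence. Then $\beta_s\approx38^\circ$ and $\beta_d\approx50^\circ$.
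\end{remark}

\begin{remark}
Near design, K\"uchemann's classification therefore depends on the type of the edge. For $\beta_s<\beta<\beta_d$, a shallower wing carries a bulging shock as in (c), but a deeper wing carries a single re-entrant shock with no branching. For $\beta<\beta_s$, a deeper wing cannot keep the regular pattern, which agrees with (a). We do not construct the branched or detached flows expected outside the stable range. We also do not treat $\beta=\beta_s,\beta_d$ or rotational flow.
\end{remark}

The paper is organized as follows. Section \ref{s2} reduces Problem A to Problem B, a quasilinear wave equation on a triangle in the hyperbolic plane, with time $t\sim\log|x|$. Section \ref{s3} proves the energy estimate, which is the main new ingredient, and then Theorem \ref{main}. Section \ref{s4} proves Theorem \ref{off}. Appendix \ref{app} contains the computations on the shock polar.

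\section{The design flow in conical coordinates and the fixed boundary problem}\label{s2}

Until Section \ref{s4} we assume $\beta_s<\beta_\pm<\beta_d$.

\subsection{Structure of the shock layer}
We write $y$ for points of the reference pyramid $\cP$. The linearization of \eqref{pot} at $\bar{\bm v}$ has the matrix $G=\operatorname{diag}(1,1,1-M^2)$. With $y_0=y_3/\sqrt{M^2-1}$, it is the wave operator of the metric $-dy_0^2+dy_1^2+dy_2^2$. In the coordinates $(y_0,y_1,y_2)$ the design shock is $y_1=-my_0$, and the leading edges have directions $(1,-m,\pm m\cot\beta_\pm)$. These are timelike exactly when $\beta_\pm>\beta_s$. Thus
\[
\cP=\{e^t\xi:\ t\in\R,\ \xi\in\Omega\},
\]
where $\Omega$ is a geodesic triangle in the unit hyperboloid $\mathbb H^2$. Derivatives, distances and measures on $\Omega$ refer to the hyperbolic metric.

The vertices of $\Omega$ are $O$ (the ridge) and $E_\pm$ (the leading edges). Let $\Gamma=E_-E_+$ be the shock side, $\Gamma_w$ the union of the other two sides, and $N$ the outer unit normal. The angle at $O$ is $\omega_O=\pi-\beta_+-\beta_-<\pi$. The foot of the perpendicular from $O$ to $\Gamma$ is $P=(1,-m,0)/\sqrt{1-m^2}$.

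Let $d_\pm=\operatorname{dist}(E_\pm,P)$, and let $\omega_\pm\in(0,\pi/2)$ be the angle at $E_\pm$. We drop the sign $\pm$ when working on one side. In geodesic polar coordinates $(\ell,\theta)$ at $E$, with $\theta=0$ on $\Gamma$, the sector
\[
\Sigma=\{0<\ell<d,\ 0<\theta<\omega\}
\]
lies in the right triangle $EPO$. The two sectors are disjoint, and their radii $\theta=0$ cover $\Gamma$. In each sector put
\begin{equation}\label{AB}
s=\sinh\ell,\quad S=\sinh d,\quad A=\cosh(d-\ell),\quad B=\sinh(d-\ell),\quad \mu_0=\frac S{2s}.
\end{equation}
Outside the sectors put $A=1$, $B=0$, $\mu_0=\frac12$, and, as a weight, $\ell=1$. Then $A$, $B\partial_\ell$ and $\mu_0$ are locally Lipschitz on $\overline\Omega\setminus\{E_\pm\}$. With $'=d/d\ell$, in each sector
\begin{equation}\label{ids}
A'=-B,\quad B'=-A,\quad A+B\coth\ell=2\mu_0,\quad (B\mu_0)'=-2\mu_0^2 .
\end{equation}

\begin{lemma}\label{geo}
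Let $\kappa=\nu/m$ and $D=\partial_t+1$. For a perturbation $e^tw(t,\xi)$ of the potential, the linearization of $H=0$ is
\[
\partial_Nw+\kappa Y=0\quad\text{on }\Gamma,\qquad Y\doteq A\,Dw+B\,\partial_\ell w .
\]
For $\beta>\beta_s$, the condition $\beta<\beta_d$ is equivalent to
\begin{equation}\label{weak}
\kappa S>\tan\omega .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Bvec}, the linearized condition is the vanishing of the derivative along
\[
(1+\nu)\partial_{y_1}-\frac{m^2+\nu}m\partial_{y_0}=(\partial_{y_1}-m\partial_{y_0})-\kappa(\partial_{y_0}-m\partial_{y_1})=-\sqrt{1-m^2}\,(N+\kappa P).
\]
If $z$ is signed arclength on $\Gamma$ from $P$, the derivative of $e^tw$ along the constant vector $P$ is $\cosh z\,Dw-\sinh z\,\partial_zw$. This equals $Y$. Next, the coordinates of $E$ and $P$ give $S^2=m^2/((1-m^2)\tan^2\beta-m^2)$. Since $\tanh\operatorname{dist}(O,P)=m$, the right triangle gives $\tan\omega=m/S$. Hence $\kappa S/\tan\omega=\nu/((1-m^2)\tan^2\beta-m^2)$.
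\end{proof}

\subsection{Simplification of Problem A}
We use a partial hodograph transformation (cf.\ \cite{MT}) along $\bm e_3$. This direction is tangent to both faces of $\mathcal W$ and transversal to the shock. For $u$ on $\overline\cP$ with small gradient, vanishing on the leading edges, set
\begin{equation}\label{hodo}
\mathcal X(y)=\Psi\big(y+u(y)\bm e_3\big),\qquad \Phi(\mathcal X(y))=\Phi^-(\mathcal X(y))-\Lambda\,\bm n\cdot y .
\end{equation}
The map $\mathcal X$ is bi-Lipschitz and takes $\mathcal W$ onto $\Psi(\mathcal W)$. It takes the third face of $\cP$ to a surface that spans the leading edges and on which $\Phi=\Phi^-$. The velocity is
\[
\nabla\Phi=\nabla\Phi^--\Lambda(\nabla\mathcal X)^{-T}\bm n ,
\]
which is a function of $(y,u,\nabla u)$.

Consider the Lagrangian $\mathcal L=-\gamma^{-1}\rho(\nabla\Phi)^\gamma\det\nabla\mathcal X$. A variation $\dot u$ that vanishes near the shock face leaves $\mathcal X(\cP)$ fixed. It changes $\Phi$ by $\dot\Phi=\big(\nabla(\Phi^--\Phi)\cdot\partial_3\Psi\big)\dot u$, and the factor is close to $\Lambda\sin\chi>0$. The first variation of $\int\mathcal L\,dy$ is $\int\rho\nabla\Phi\cdot\nabla\dot\Phi\,dx$. So \eqref{pot} and the slip condition are equivalent to the Euler--Lagrange equation of $\mathcal L$ and its natural boundary condition on $\mathcal W$.

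For the design data, $\nabla\Phi=\bar{\bm v}+\Lambda\sin\chi\,\nabla u/(1+\partial_3u)$. Therefore
\[
\mathcal L=c_0+c_1\partial_3u+\tfrac12\bar\rho\Lambda^2\sin^2\!\chi\;G(\nabla u,\nabla u)+O(|\nabla u|^3).
\]
The first two terms affect neither the equation nor the wall condition. We discard them and divide by $\bar\rho\Lambda^2\sin^2\chi$. Put
\[
u=e^tw,\qquad p=(p_0,p_1,p_2)=(Dw,\nabla w),\qquad U=(w,p),\qquad \bar a(p,p)=-p_0^2+|\nabla w|^2 .
\]
The action is then a constant multiple of $\iint e^{3t}\big(\frac12\bar a(p,p)+\mathsf R(t,\xi,U)\big)$. Let $(R^0,R)=\partial_p\mathsf R$ and $R^*=2R^0-\partial_w\mathsf R$. Together with Lemma \ref{geo}, this gives the following problem.

\medskip
\begin{center}\fbox{\parbox{0.88\linewidth}{\textbf{Problem B.} Find $w$ on $\R\times\overline\Omega$ that satisfies \eqref{PB}.}}\end{center}
\begin{equation}\label{PB}
\begin{cases}
(\partial_t+2)p_0-\Delta w=\partial_tR^0+\dv R+R^*&\text{in }\R\times\Omega,\\
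(\nabla w+R)\cdot N=0&\text{on }\R\times\Gamma_w,\\
\partial_Nw+\kappa Y=R^s&\text{on }\R\times\Gamma,\\
w=0&\text{on }\R\times\{E_\pm\}.
\end{cases}
\end{equation}
Here $R^s$ is the remainder in the condition $H=0$, extended smoothly to $\xi\in\overline\Omega$. Each of $R^0,R,R^*,R^s$ is a smooth function of $(t,\xi,U)$ for small $U$. By \eqref{data}, each is the sum of two terms:
\begin{itemize}
\item a function independent of $t$ that vanishes to second order at $U=0$;
\item a function whose derivatives up to order $15$ are $O(\varepsilon)$, uniformly in $t$.
\end{itemize}
The last line of \eqref{PB} expresses attachment. As in the elliptic problem of \cite{CCX}, it is a genuine additional condition.

Let $r$ be the distance to the nearest vertex of $\Omega$. By \eqref{weak} we can fix $\alpha\in(0,\frac12)$ with
\begin{equation}\label{alpha}
1+\alpha<\min\big\{\pi/\omega_O,\ \arctan(\kappa S_\pm)/\omega_\pm\big\}.
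\end{equation}
Define $[w]=\sup\big(|U|+|\partial_tU|+r^{1-\alpha}|\nabla U|\big)$. We consider functions $w$ that are $C^1$ on $\R\times\overline\Omega$ and $C^2$ away from the vertices.

\begin{theorem}\label{thmB}
There are $\eta_0,\varepsilon_0,C>0$ such that, for $\varepsilon\le\varepsilon_0$, Problem B has exactly one solution with $[w]\le\eta_0$. This solution satisfies $[w]\le C\varepsilon$.
\end{theorem}

\section{Analysis of the flow in the shock layer}\label{s3}

We use Rothe's method. For $h>0$ let $\delta f(t)=(f(t)-f(t-h))/h$, and for $h=0$ let $\delta=\partial_t$. From now on $D=\delta+1$, and $p$, $U$, $Y$ are formed with this $D$. The variable $t$ remains continuous. For $h>0$ the problem is elliptic in $\xi$, and it can be solved by the continuity method once estimates independent of $h$ are available.

These estimates come from the linear problem
\begin{equation}\label{lin}
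\begin{cases}
-\delta(a^0\cdot p)-\nabla_i(a^i\cdot p)+2p_0=f+\dv F&\text{in }\R\times\Omega,\\
(a^i\cdot p+F^i)N_i=0&\text{on }\R\times\Gamma_w,\\
\partial_Nw+\kappa Y=g&\text{on }\R\times\Gamma,\\
w=0&\text{on }\R\times\{E_\pm\}.
\end{cases}
\end{equation}
The index $i=1,2$ is summed, and $a^0,a^1,a^2$ are the rows of a symmetric form $a(t,\xi)$ with
\begin{equation}\label{coef}
|a-\bar a|+|\partial_ta|+r^{1-\alpha}|\nabla a|\le\eta .
\end{equation}

\subsection{Energy estimate}
Write $\|\cdot\|$ and $\|\cdot\|_\Gamma$ for the norms of $L^2(\R\times\Omega)$ and $L^2(\R\times\Gamma)$. Put
\begin{gather*}
\cN(w)^2=\|\ell^{(\alpha-1)/2}p\|^2+\|\ell^{-3/2}w\|^2+\|p\|_\Gamma^2+\|w/\ell\|_\Gamma^2,\\
\|F\|_1=\|F\|+\|\delta F\|+\|\nabla F\| .
\end{gather*}

\begin{proposition}\label{energy}
Let $\eta$ and $h\ge0$ be small. If $w$ solves \eqref{lin}, with $U\in L^2(\R;H^1\cap L^\infty)$ and $\delta U\in L^2(\R\times\Omega)$, then
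\[
\cN(w)\le C\big(\|f\|+\|F\|_1+\|g\|_\Gamma\big),
\]
where $C$ is independent of $h$.
\end{proposition}

\begin{proof}
\emph{Step 1. The multiplier identity.} We have $\delta(a^0\cdot p)=a^0\cdot\delta p+O(\eta)|p(t-h)|$ and $\delta=D-1$. So the equation can be written as
\[
-a^0\cdot Dp-\nabla_i(a^i\cdot p)+p_0=\tilde f+\dv F,\qquad \|\tilde f-f\|\le C\eta\|p\| .
\]
Multiply by $\cM w=X\cdot p+\mu w$, where the spatial part $(X^i)$ of $X$ is tangent to $\Gamma_w$. Integrate by parts in $\xi$ only, using $\nabla_ip_0=Dp_i$ and $Dw=p_0$. The result is
\begin{multline}\label{ident}
\iint\big(Q(U,\delta U)+Q(U)+K\big)+\iint_\Gamma J\\
=\iint\big(\tilde f\,\cM w-F\cdot\nabla\cM w\big)+\iint_\Gamma(F\cdot N)\,\cM w .
\end{multline}
Here $Q(\cdot,\cdot)$ is the symmetric bilinear form associated with $Q(U)$, and
\begin{align*}
Q(U)&=X^0a(p,p)-2(a^0\cdot p)\,\cM w,\\
K&=(a^i\cdot p)(\nabla_iX\cdot p+w\nabla_i\mu)+(\mu-\tfrac12\nabla_iX^i)\,a(p,p)-\tfrac12X^i(\nabla_ia)(p,p)+p_0\cM w,\\
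J&=\tfrac12X^iN_i\,a(p,p)-N_i(a^i\cdot p)\,\cM w .
\end{align*}
The terms containing $DU$ combine to $Q(U,DU)=Q(U,\delta U)+Q(U)$. All our multipliers satisfy
\[
|X|+\ell|\nabla X|+\ell|\mu|+\ell^2|\nabla\mu|\le C,
\]
and $X^i=0$ near $O$. Since $|w|\le C\ell\|U(t)\|_{L^\infty}$, the integrals converge and the vertices contribute nothing.

\emph{Step 2. The main multiplier.} For $a=\bar a$ we would use $Ap_0+B\partial_\ell w+\mu_0w$. Its vector field is obtained by rotating $P$ about the leading edge, so it is tangent to the wall and equals $P$ on the shock. Near $E$ it combines the energy multiplier with that of Morawetz \cite{Mo}. It has to be corrected, because $a$ differs from $\bar a$ at $E$ itself.

In $\Sigma$, use the orthonormal components $p_\ell=\partial_\ell w$ and $p_\theta=s^{-1}\partial_\theta w$. Let $\mathring a(t,\theta)$ be the limit of the components of $a$ in this frame as $\ell\to0$. Then $a=\mathring a+O(\eta\ell^\alpha)$. Put
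\[
k_0=\mathring a^{\theta0}/\mathring a^{\theta\theta},\qquad k_1=\mathring a^{\theta\ell}/\mathring a^{\theta\theta},\qquad \hat p=p_\theta+k_0p_0+k_1p_\ell .
\]
Define $j_0(t,\theta)$ and $j_1(t,\theta)$ by
\[
\partial_\theta j_0=(S+j_1)k_0,\qquad \partial_\theta j_1=(S+j_1)k_1,\qquad j_0=j_1=0\ \text{ at }\theta=0 .
\]
These functions and their $t$-derivatives are $O(\eta)$. Let $\zeta(\ell)$ be a cutoff that equals $1$ near $\ell=0$ and vanishes for $\ell\ge d/2$ and outside the sectors. Set
\[
\cM_1w=Ap_0+Bp_\ell+\mu_0w+\zeta\Big(j_0p_0+j_1p_\ell+\frac{j_1}{2s}w\Big).
\]
By \eqref{ids} and the choice of $j_0,j_1$, in $\Sigma$ we have
\begin{gather*}
\mu-\tfrac12\nabla_iX^i=A+O(\eta),\qquad \nabla_\ell X\cdot p=-Bp_0-Ap_\ell+O(\eta)|p|,\\
\nabla_\theta X\cdot p=\frac{S+j_1}s\,\hat p-Ap_\theta+O(\eta)|p|,\qquad a^\theta\cdot p=\mathring a^{\theta\theta}\hat p+O(\eta\ell^\alpha)|p| .
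\end{gather*}
The point of the correction is that the singular part of $(a^\theta\cdot p)(\nabla_\theta X\cdot p)$ is now a square.

Call an expression \emph{negligible} if it is a sum of terms of the forms
\begin{equation}\label{negl}
O(\eta)\big(\ell^{\alpha-1}|p|^2+\ell^{-1}\hat p^2+\ell^{-3}w^2\big),\qquad \zeta\ell^{-2}w\,(l_0p_0+l_1p_\ell),
\end{equation}
where $l_0,l_1$ depend only on $(t,\theta)$ and are $O(\eta)$ together with their $t$-derivatives. Terms of the second form come from $(a^\ell\cdot p)\,w\,\partial_\ell\mu$, after $p_\theta$ is expressed through $\hat p$. Integrate the term with $l_1$ by parts in $\ell$, and write $wp_0=w^2+w\,\delta w$ in the term with $l_0$. This reduces them to the first form, plus $\zeta\ell^{-2}l_0\,w\,\delta w$.

Up to negligible terms, in $\Sigma$,
\[
Q(U)=A|p|^2+2Bp_0p_\ell+2\mu_0wp_0,\qquad K=2\mu_0\hat p^2+\mu_0'wp_\ell+\mu_0wp_0 .
\]
Hence, up to negligible terms,
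\begin{equation}\label{bulk}
Q(U)+K=A\Big(p_0+\frac BAp_\ell\Big)^2+\frac{p_\ell^2}A+Ap_\theta^2+2\mu_0\hat p^2+\mu_0'wp_\ell+3\mu_0w^2+3\mu_0w\,\delta w .
\end{equation}
Outside the sectors,
\[
Q(U)+K=\tfrac32(|p|^2+w^2)+3\mu_0w\,\delta w+O(\eta)|U|^2 .
\]
On $\Gamma$ we have $X^iN_i=0$ and $\cM_1w=Y+\mu_0w$. Therefore
\[
J=\kappa Y(Y+\mu_0w)+O(|g|+\eta|p|)\,(|p|+|w|/\ell).
\]

\emph{Step 3. Coercivity.} Write $Y(Y+\mu_0w)=(Y-\mu_0w)^2+3\mu_0wY-\mu_0^2w^2$. We use $(B\mu_0)'=-2\mu_0^2$, $B(d)=0$ and the attachment condition $w(E)=0$ to get
\begin{equation}\label{bdry}
\int_0^dY(Y+\mu_0w)\,d\ell=\int_0^d\Big((Y-\mu_0w)^2+\Big(3A\mu_0+\frac{S^2}{2s^2}\Big)w^2+3A\mu_0w\,\delta w\Big)d\ell .
\end{equation}

In $\Sigma$ the area element is $s\,d\ell\,d\theta$. With $T=\tan(\omega-\theta)$ one has
\begin{equation}\label{poinc}
\int_0^\omega(2Tw\,\partial_\theta w-T^2w^2)\,d\theta=\int_0^\omega w^2d\theta-\tan\omega\;w^2|_{\theta=0}.
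\end{equation}
Apply $\hat p^2\ge2T\hat pw/s-T^2w^2/s^2$ to half of the term $2\mu_0\hat p^2$ in \eqref{bulk}. On the right, replacing $\hat p$ by $p_\theta$ costs only negligible terms. So this half contributes at least
\begin{equation}\label{gain}
\int_0^d\frac S{2s^2}\Big(\int_0^\omega w^2d\theta-\tan\omega\;w^2|_{\theta=0}\Big)d\ell .
\end{equation}
The boundary term in \eqref{gain} and the term $\kappa S^2w^2/(2s^2)$ coming from \eqref{bdry} add up to
\[
\frac S{2s^2}(\kappa S-\tan\omega)\,w^2 .
\]
This is positive by \eqref{weak}.

It remains to bound $\mu_0'wp_\ell$. We have $-\mu_0's=\frac12\cosh\ell\,(S/s-1)+\frac12\cosh\ell$, and the first summand vanishes at $\ell=d$. Integrating that summand by parts gives
\[
\int_0^d\mu_0'wp_\ell\,s\,d\ell=-\int_0^d\Big(\frac S{4s^2}+\frac s4\Big)w^2d\ell-\frac12\int_0^d\cosh\ell\;wp_\ell\,d\ell .
\]
Since $A\cosh\ell\le\cosh d\le S\coth\ell$,
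\[
\tfrac12\cosh\ell\,|wp_\ell|\le\frac s{2A}p_\ell^2+\frac{A\cosh^2\ell}{8s}w^2\le\frac s{2A}p_\ell^2+\frac S8\Big(1+\frac1{s^2}\Big)w^2 .
\]
The total coefficient of $w^2\,d\ell\,d\theta$ is therefore at least
\[
\frac{3S}2+\frac S{2s^2}-\frac S{4s^2}-\frac s4-\frac S8-\frac S{8s^2}\ \ge\ S+\frac S{8s^2}.
\]
The unused half $\mu_0\hat p^2$ absorbs the errors in \eqref{negl} that contain $\hat p$. Thus, for $\cM_1$, the left side of \eqref{ident} is at least
\begin{equation}\label{first}
\int\cE_1(U,\delta U)\,dt+c\,\cN_1^2-C\eta\,\cN^2-C\|g\|_\Gamma\,\cN ,
\end{equation}
where
\begin{gather*}
\cN_1^2=\|p\|^2+\|\ell^{-3/2}w\|^2+\|Y\|_\Gamma^2+\|w/\ell\|_\Gamma^2,\\
\cE_1(U)=\int_\Omega\big(Q(U)+3\mu_0w^2+\zeta l_0\ell^{-2}w^2\big)+3\kappa\int_\Gamma A\mu_0w^2 .
\end{gather*}

\emph{Step 4. A lower bound for the energy.} Let $I(U)=\int_\Omega(|p|^2+w^2/\ell^2)$. Regard $p_0$ and $w$ as independent functions on $\Omega$, with $w$ Lipschitz and $w(E_\pm)=0$. We claim that
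\begin{equation}\label{gard}
\cE_1(U)\ge c\,I(U)-C\int_\Omega w^2 .
\end{equation}
It suffices to take $\eta=0$, because the terms depending on $\eta$ are bounded by $C\eta I(U)$. Outside the sectors the integrand $|p|^2+wp_0+\frac32w^2$ is positive definite. In $\Sigma$, fix $\lambda$ with $\max(\frac12,\tanh^2d)<\lambda<1$. Then
\[
Q(U)\ge(1-\lambda)Ap_0^2+\Big(A-\frac{B^2}{\lambda A}\Big)p_\ell^2+Ap_\theta^2-\frac{2B\mu_0}{\lambda A}wp_\ell-\frac{\mu_0^2}{\lambda A}w^2 .
\]
The coefficient of $p_\ell^2$ is bounded below by a positive constant. Since $2B\mu_0s/A=S\tanh(d-\ell)$, the cross term integrates to $O(\int_\Sigma w^2/\ell)$. Also $\mu_0^2/(\lambda A)\le A/(2s^2)+C/\ell$.

By \eqref{poinc}, $\int(\partial_\theta w)^2d\theta\ge\int w^2d\theta-\tan\omega\,w^2|_{\theta=0}$. Apply this to $\frac34Ap_\theta^2$. It yields $\frac34Aw^2/s^2$ in the interior, at the cost of $\frac34(A/s)\tan\omega\,w^2$ on $\Gamma$. By \eqref{weak}, this cost is less than the boundary term $3\kappa A\mu_0w^2=\frac32(A/s)\kappa Sw^2$. Finally, $\ell^{-1}$ is bounded by an arbitrarily small multiple of $\ell^{-2}$ plus a constant. This proves \eqref{gard}.

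\emph{Step 5. Two auxiliary multipliers.} Let $\cM_2w$ be the derivative of $w$ along the unit radial field issuing from $O$, cut off in a small neighbourhood of $O$. This field is tangent to $\Gamma_w$, and $X^iN_i\ge c$ on $\Gamma$. On $\Gamma$ we have $\partial_Nw=g-\kappa Y$ and $p_0=(Y-Bp_\ell)/A$, with $B/A\le\tanh d<1$. Hence, for $\cM_2$,
\[
J\ge c|p|^2-C(Y^2+g^2),\qquad |Q(U)|+|K|\le C(1+\eta\ell^{\alpha-1})|p|^2 .
\]

Let $\cM_3w=\zeta\ell^\alpha\big(p_\ell+w/(2\ell)\big)$. Near $\ell=0$, the leading terms of $K$ that are quadratic in $p$ are
\[
\ell^{\alpha-1}\Big(\frac\alpha2(p_0^2+p_\ell^2)+\Big(1-\frac\alpha2\Big)p_\theta^2+O(\eta)|p|^2\Big).
\]
The other singular terms are $O(\ell^{\alpha-2}|w||p|)$. Hence, for $\cM_3$,
\[
Q(U)+K\ge c\,\ell^{\alpha-1}|p|^2-C(|p|^2+\ell^{-3}w^2),\qquad |J|\le C(|p|^2+w^2/\ell^2).
\]

Take $\cM=\cM_1+\lambda_1\cM_2+\lambda_1^2\cM_3$, with $\lambda_1>0$ small and fixed, and then take $\eta$ small. By \eqref{first}, the left side of \eqref{ident} is at least
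\[
\int\cE_t(U,\delta U)\,dt+c\,\cN^2-C\|g\|_\Gamma^2 .
\]
The total energy $\cE_t$ differs from $\cE_1$ by $O(\lambda_1)I$, so it still satisfies \eqref{gard}. Also $|\partial_t\cE_t|\le C\eta I$. For $h>0$,
\[
\int\cE_t(U,\delta U)\,dt=\frac12\int\frac{\cE_t-\cE_{t+h}}h(U(t))\,dt+\frac h2\int\cE_t(\delta U)\,dt\ge-C(\eta+h)\cN^2,
\]
where we used \eqref{gard} and $\delta w=p_0-w$. For $h=0$, an integration by parts in $t$ gives the same bound.

\emph{Step 6. The right side.} The terms with $\tilde f$ and $F\cdot N$ are bounded by $C(\|\tilde f\|+\|F\|_1)\cN$. For the remaining term,
\[
F\cdot\nabla\cM w=F^i(X^0Dp_i+X^k\nabla_kp_i)+O\big(|F|(|p|/\ell+|w|/\ell^2)\big),
\]
with $k=1,2$ summed. Move $D$ and $X^k\nabla_k$ onto $F$. There is no boundary term on $\Gamma_w$, and the one on $\Gamma$ is at most $C\|F\|_\Gamma\|p\|_\Gamma$. Since $\alpha<1$, we have $\|\ell^{-(1+\alpha)/2}F\|\le C\|F\|_1$. So $|\iint F\cdot\nabla\cM w|\le C\|F\|_1\cN$, and the proposition follows.
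\end{proof}

To treat data that do not decay, let $\varpi(t)=\operatorname{sech}\sigma(t-t_0)$. If $w$ solves \eqref{lin}, then $\varpi w$ solves \eqref{lin} with data $\varpi f,\varpi F,\varpi g$ plus commutator terms. These terms are bounded by $C\sigma\cN(\varpi w)$ in the norms of Proposition \ref{energy}. We fix $\sigma>0$ small and obtain
\begin{equation}\label{wt}
\cN(\varpi w)\le C\big(\|\varpi f\|+\|\varpi F\|_1+\|\varpi g\|_\Gamma\big)
\end{equation}
uniformly in $t_0$ and $h$, whenever $\varpi w$ has the regularity required in Proposition \ref{energy}.

\subsection{Estimates in the cross section}
Let $Z_0=\dot Z_1=L^2(\Omega)$ and $Z_1=H^1(\Omega)$. For $n=2,3$ define
\[
\|f\|_{Z_n}=\|f\|_{L^2}+\sum_{j=1}^n\|r^{j-1-\alpha}\nabla^jf\|_{L^2},\qquad
\|f\|_{\dot Z_n}=\sum_{j=0}^{n-1}\|r^{j-\alpha}\nabla^jf\|_{L^2}.
\]
Hardy's inequality, and Sobolev's inequality on dyadic annuli, give the following facts.
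\begin{itemize}
\item $Z_n\subset Z_{n-1}\subset\dot Z_n$, and $\nabla Z_n\subset\dot Z_n$.
\item $\|w\|_{Z_n}\le C\|(w,\nabla w)\|_{Z_{n-1}}$.
\item $|f|+r^{1-\alpha}|\nabla f|\le C\|f\|_{Z_3}$.
\item Near a vertex, an element of $Z_2$ is a constant plus a function in $r^{1+\alpha}L^2$.
\item Multiplication is bounded from $Z_3\times Z_n$ to $Z_n$, and smooth functions act smoothly on $Z_3$.
\end{itemize}
Let $V_n=\{w:\ w,\nabla w\in Z_n,\ w(E_\pm)=0\}$ and
\[
Lw=\Big(2w-\Delta w,\ \ \partial_Nw|_{\Gamma_w},\ \ \big(\partial_Nw+\kappa(Aw+B\partial_\ell w)\big)|_\Gamma\Big).
\]
Let $\mathcal D_n$ be the product of $\dot Z_n$ and the spaces of traces of $Z_n$ on the three sides.

We use two standard results for an elliptic operator with smooth coefficients on a polygon, with a smooth oblique derivative condition on each side. The \emph{exponents} at a vertex are the numbers $\lambda$ for which the frozen principal parts have a null solution $r^\lambda\phi(\theta)$.
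\begin{itemize}
\item[(K)] (\cite{Ko}, \cite[Ch.~6]{KMR}) Suppose that no exponent has real part in $[\lambda_1,\lambda_2]$. Let $w$ be a solution with $r^{j-1-\lambda_1}\nabla^jw\in L^2$ for $j\le1$. If the data are those of some function $\tilde w$ with $r^{j-1-\lambda_2}\nabla^j\tilde w\in L^2$ for $j\le n+1$, then $w$ has this property as well. At a Neumann--Neumann corner the same holds for an $H^1$ solution minus a constant, provided that no exponent has real part in $(0,\lambda_2]$.
\item[(G)] (\cite[Chs.~4--5]{Gr}) If no exponent has real part $1$, then $\|w\|_{H^2}$ is bounded by the $L^2$ norm of the equation, the $H^{1/2}$ norms of the boundary data, and $\|w\|_{H^1}$.
\end{itemize}

\begin{lemma}\label{ell}
The operator $L:V_n\to\mathcal D_n$ is an isomorphism for $n=2,3$. For $n=1$ we have $\|w\|_{V_1}\le C(\|Lw\|_{\mathcal D_1}+\|w\|_{H^1})$.
\end{lemma}

\begin{proof}
The exponents at $O$ are $j\pi/\omega_O$, $j\in\mathbb Z$. At $E$, the function $\ell^\lambda\cos\lambda(\omega-\theta)$ shows that they are $0$ and the roots of $\tan\lambda\omega=\kappa S$. By \eqref{alpha}, none lies in $(0,1+\alpha]$. The case $n=1$ now follows from (G).

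For $n=2,3$ we first find a weak solution. The bilinear form of $L$ is
\[
\int_\Omega(\nabla w\cdot\nabla\psi+2w\psi)+\kappa\int_\Gamma(Aw+B\partial_\ell w)\psi .
\]
Let $\varrho=\min(\ell,\ell_0)$ with $\ell_0$ small and fixed. Substitute $w=\varrho^{\lambda}\tilde w$ and $\psi=\varrho^{-\lambda}\tilde\psi$, where $\tilde w,\tilde\psi$ lie in $\mathcal H=\{f\in H^1:\ f/\ell\in L^2\}$. Traces of elements of $\mathcal H$ lie in $H^{1/2}_{00}(\Gamma)$, so the form is bounded on $\mathcal H$. For $\tilde\psi=\tilde w$ it equals
\[
\int_\Omega\big(|\nabla\tilde w|^2+(2-\lambda^2|\nabla\log\varrho|^2)\tilde w^2\big)+\kappa\int_\Gamma\big(\tfrac32A+\lambda B\,\partial_\ell\log\varrho\big)\tilde w^2 .
\]
Poincar\'e's inequality in $\theta$ gives $\int_\Omega\tilde w^2/\ell^2\le C\|\tilde w\|_{H^1}^2+C\int_\Gamma\tilde w^2/\ell$. So the form is coercive for small $\lambda>0$, and the Lax--Milgram theorem gives a unique weak solution. This also proves that $L$ is injective on $V_n$.

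Since $1$ is not an exponent, the two boundary operators at each vertex are linearly independent. We can therefore subtract a smooth function, vanishing at the vertices, that removes the vertex values of the boundary data. Then (K), with $\lambda_2=1+\alpha$, shows that the solution lies in $V_n$.
\end{proof}

For a solution of \eqref{lin} with $a=\bar a$ and $w(t)\in V_3$, Lemma \ref{ell} gives, at each $t$ and for $n=1,2,3$,
\begin{equation}\label{rung}
\|U\|_{Z_n}\le C\big(\|U\|_{Z_{n-1}}+\|\delta U\|_{Z_{n-1}}+\|f\|_{\dot Z_n}+\|F\|_{Z_n}+\|g\|_{Z_n}\big).
\end{equation}
Here $g$ denotes any extension of the shock datum to $\Omega$.

\subsection{Proof of the main theorem}
Let $\zeta_0(t)$ be a cutoff equal to $1$ on a long interval, with derivatives bounded independently of the length. For $h>0$ and $\vartheta\in[0,1]$, let $(\mathrm B_{h,\vartheta})$ be problem \eqref{PB} with $\partial_t$ replaced by $\delta$, and with $R^0,R,R^*,R^s$ multiplied by $\vartheta\zeta_0(t)$. We keep the same notation for these products. Put $\|f\|_{Z,*}=\sup_{t_0}\|\varpi f\|_{L^2(\R;Z)}$ and
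\[
\tn w=\sum_{j=0}^{10}\sup_{t_0}\cN(\varpi\partial_t^jw)+\sum_{n=1}^3\sum_{j=0}^{10-n}\|\partial_t^jU\|_{Z_n,*}.
\]
Sobolev's inequality in $t$ gives
\begin{equation}\label{sob}
\sup_t\|\partial_t^jU\|_{Z_3}\le C\tn w\qquad(j\le6).
\end{equation}

\emph{Step 1. An a priori estimate.} Let $w\in H^{11}(\R;V_3)$ solve $(\mathrm B_{h,\vartheta})$, with $\varepsilon+\tn w$ small. We claim that
\begin{equation}\label{apr}
\tn w\le C_1\big(\varepsilon+\tn w^2\big),
\end{equation}
where $C_1$ is independent of $h$, $\vartheta$ and $\zeta_0$.

Let $\mathcal R$ be any of $R^0,R,R^*,R^s$. Consider a product of $t$-derivatives of $U$ of total order at most $11$. All factors except the highest have order at most $5$, so they are bounded in $Z_3$ by \eqref{sob}. The chain rule and the structure of $\mathcal R$ therefore give
\begin{equation}\label{Rb}
\|\partial_t^j\mathcal R\|_{Z_n,*}+\|\partial_t^{j}\mathcal R\|_{L^2(\Gamma),*}\le C\big(\varepsilon+\tn w^2\big)\qquad(0\le n\le3,\ j+n\le10).
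\end{equation}
In all these norms $\delta$ is dominated by $\partial_t$, uniformly in $h$.

For $j\le9$, the function $\partial_t^jw$ solves \eqref{lin} with
\[
a=\bar a,\qquad f=\partial_t^j(\delta R^0+R^*),\qquad F=\partial_t^jR,\qquad g=\partial_t^jR^s .
\]
Then \eqref{wt} and \eqref{Rb} bound $\cN(\varpi\partial_t^jw)$ by the right side of \eqref{apr}.

For $j=10$, write
\[
\partial_t^{10}(R^0,R)=(a-\bar a)\,\partial_t^{10}p+(F^0,F),\qquad a=\bar a+\vartheta\zeta_0\,\partial_p^2\mathsf R(t,\xi,U).
\]
The form $a$ is symmetric, and it satisfies \eqref{coef} by \eqref{sob}. Apart from $\partial_t^{10}w$, the remainder $(F^0,F)$ contains only $\partial_t^jU$ with $j\le9$. The norm $\tn w$ controls each of these quantities in $L^2$, together with its $\delta$-difference and its spatial gradient. Hence
\[
\|\varpi(F^0,F)\|_1\le C(\varepsilon+\tn w^2).
\]
Now $\partial_t^{10}w$ solves \eqref{lin} with this $a$ and $F$, with $f=\delta F^0+\partial_t^{10}R^*$, and with $g=\partial_t^{10}R^s$. So \eqref{wt} bounds $\cN(\varpi\partial_t^{10}w)$ in the same way.

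Finally, apply \eqref{rung} to $\partial_t^jw$ for $j\le10-n$, successively for $n=1,2,3$, and use \eqref{Rb}. This proves \eqref{apr}.

\emph{Step 2. The linearized operator.} Fix $h>0$ small, so that $\delta$ is a bounded operator. The linearization of $(\mathrm B_{h,\vartheta})$ at a function with $\tn w$ small has the form \eqref{lin}, with $a$ as above and with small additional terms. Proposition \ref{energy} absorbs these terms. Any wall datum in the trace space can be written as $F\cdot N$ with $F\in Z_3$. Next apply \eqref{rung} for $n=1,2,3$, moving $(a-\bar a)p$ to the right side. This gives
\begin{equation}\label{iso}
\|\dot w\|_{L^2(\R;V_3)}\le C_h\|\text{data}\|_{L^2(\R;\mathcal D_3)}
\end{equation}
for solutions $\dot w$ of the linearized problem. The same bound holds along the segment joining this operator to the one for $\vartheta=0$.

For $\vartheta=0$, the Fourier transform in $t$ gives a family of operators $V_3\to\mathcal D_3$, depending continuously on the frequency. Each is a compact perturbation of $L$, so it has index zero. Localizing \eqref{iso} in frequency shows that they are uniformly bounded below. They are therefore uniformly invertible. By Plancherel's theorem and the continuity method, the linearization is an isomorphism from $L^2(\R;V_3)$ to $L^2(\R;\mathcal D_3)$. Its coefficients are Lipschitz in $t$ with values in $Z_3$. Difference quotients then show that it is also an isomorphism from $H^1(\R;V_3)$ to $H^1(\R;\mathcal D_3)$, with inverse bounded by $C_h$.

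\emph{Step 3. Existence.} The equations $(\mathrm B_{h,\vartheta})$ define a smooth map between the last two spaces, and $w=0$ is a solution for $\vartheta=0$. The implicit function theorem continues it to a branch $w_\vartheta$ as long as $\tn{w_\vartheta}$ stays small.

Include a translation of the data in $t$ as a second parameter, as in \cite{An}. By local uniqueness, the corresponding solution is the translate of $w_\vartheta$, and it depends smoothly on both parameters. Hence $\vartheta\mapsto w_\vartheta$ is continuous into $H^{11}(\R;V_3)$. By \eqref{apr} and continuity, $\tn{w_\vartheta}\le2C_1\varepsilon$ along the branch.

Step 2 bounds $\partial_\vartheta w_\vartheta$ in $H^1(\R;V_3)$ by a constant depending on $h$ and $\zeta_0$. So the branch has a limit at the endpoint of its interval of existence. The limit satisfies the same bound by lower semicontinuity, and the implicit function theorem applies there again. The branch therefore reaches $\vartheta=1$.

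Now let $h\to0$ and $\zeta_0\to1$. By \eqref{sob}, the functions $U$ are uniformly bounded in $C^\alpha(\R\times\overline\Omega)$. A subsequence converges locally uniformly, and the limit solves \eqref{PB}. It inherits \eqref{sob}. Hence it is $C^2$ away from the vertices, and $[w]\le C\varepsilon$.

\emph{Step 4. Uniqueness.} Let $w_1,w_2$ solve \eqref{PB} with $[w_1],[w_2]\le\eta_0$. Their difference $w$ solves \eqref{lin} with $h=0$ and
\[
a=\bar a+\int_0^1\partial_p^2\mathsf R\big(t,\xi,U_2+\lambda(U_1-U_2)\big)\,d\lambda .
\]
This form is symmetric and satisfies \eqref{coef}. The flux $F$ is a small coefficient times $w$. The source $f$ is $\partial_t$ of such a term plus a small coefficient times $U$, and $g$ is a small coefficient times $U$. So the right side of \eqref{wt} is at most $C(\eta_0+\varepsilon)\cN(\varpi w)$, which forces $w=0$. This proves Theorem \ref{thmB}.

\emph{Step 5. Return to Problem A.} Formula \eqref{hodo} gives a solution of Problem A with the stated regularity and bound. The entropy condition holds by continuity. For conical data, \eqref{PB} is invariant under translations in $t$. By uniqueness $w$ is then independent of $t$, which proves (i).

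Rescaling the data translates $w$ in $t$. By compactness, every sequence of translates has a subsequence that converges locally in $C^1$ to a solution for the limiting data. Uniqueness identifies the limit as the conical solution.

If the data are conical for $|x|\ge1$, compare $w$ with that conical solution as in Step 4. The additional source terms are bounded and supported in $\{t\le C\}$. So \eqref{wt} bounds the difference of the two functions $U$ in $L^2([t_0,t_0+1]\times\Omega)$ by $Ce^{-\sigma t_0}$. Interpolation with the $C^\alpha$ bound gives a uniform algebraic rate in $|x|$. This proves (ii) and completes the proof of Theorem \ref{main}. \qed

\section{Further discussions: the flow patterns off design}\label{s4}

We now prove Theorem \ref{off}. The barrier at the edge is in the spirit of Elling's argument against strong reflections \cite{El}. The obstruction at the sonic arc is of the kind found in \cite{CFHX} for shock diffraction.

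In this section $\xi=(x_1,x_2)/x_3$. Let $\bm v_*$ be a constant state with $H(\bar{\bm v}^-,\bm v_*)=0$ and $\bm v_*=\bar{\bm v}+O(\eta)$. Write an $\eta$-close conical solution as $\Phi=\bm v_*\cdot x+x_3f(\xi)$. Then \eqref{pot} becomes
\begin{equation}\label{con}
a^{ik}\partial_{ik}f=0,\qquad a=c^2(I+\xi\otimes\xi)-\bm u\otimes\bm u,\qquad \bm u=(\Phi_{x_1},\Phi_{x_2})-\Phi_{x_3}\xi .
\end{equation}
The flow is \emph{conically subsonic} where $a>0$.

Subtracting the shock relations for $\nabla\Phi$ and $\bm v_*$ gives $\mathcal B\cdot(\nabla\Phi-\bm v_*)=0$ on the shock. After normalization, $\mathcal B$ is within $O(\eta)$ of the vector \eqref{Bvec}. Writing $\mathcal B=(\mathcal B',\mathcal B_3)$, we obtain
\begin{equation}\label{obl}
-(\mathcal B'-\mathcal B_3\xi)\cdot\nabla f+|\mathcal B_3|f=0\quad\text{on the shock}.
\end{equation}
The shock normal is $\bm n+O(\eta)$. At design, the first component of $\mathcal B'-\mathcal B_3\xi$ is $1-m^2>0$. So the derivative in \eqref{obl} is strictly outward, and $f$ has neither a positive maximum nor a negative minimum on the open shock.

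\subsection{Subsonic edges: proof of (i) and (ii)}
Take $\bm v_*=\bar{\bm v}$. For $\beta>\beta_s$, equation \eqref{con} is uniformly elliptic, and $f=0$ at both leading edges. Let $(N',N_3)$ be the outer normal of a face of $\mathcal W_b$. Then $N_3$ has the sign of $-b$, and the slip condition reads
\[
(N'-N_3\xi)\cdot\nabla f=-N_3(q+f).
\]
Thus $\tilde f=\operatorname{sgn}(b)f$ has a strictly positive outward oblique derivative on both walls. It has no minimum on an open wall. It has none at the ridge either, because minus the sum of the two oblique vectors points into the domain. The maximum principle, Hopf's lemma and \eqref{obl} now give $\tilde f>0$ except at the leading edges.

On the shock, $\Phi=\Phi^-$ means $x_3f=\Lambda\,\bm n\cdot x$. This proves (ii).

Now let $\beta>\beta_d$. Near a leading edge, make a linear change of variables that turns the design operator at the edge into the Laplacian. Let $(\varrho,\theta)$ be polar coordinates there. As in Lemma \ref{geo}, the design domain is the sector $0<\theta<\omega$. The principal boundary operators are $\varrho^{-1}\partial_\theta$ on $\theta=\omega$ and $-\varrho^{-1}\partial_\theta+\kappa S\partial_\varrho$ on $\theta=0$. This time $\kappa S<\tan\omega$. Put
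\[
\phi=\varrho^{\lambda}\cos\big(\lambda'(\omega-\theta)-\theta_0\big),
\]
with $\lambda'<\lambda<1$ close to $1$ and $\theta_0>0$ small. Then $\phi\ge c\varrho^\lambda$ and $\Delta\phi\ge c\varrho^{\lambda-2}$, and both boundary operators applied to $\phi$ are at most $-c\varrho^{\lambda-1}$.

For small $\eta$ and $\varrho\le\varrho_0$, these strict inequalities persist for the actual domain and the actual operators, including the zero-order term in \eqref{obl}. Choose $c_0>0$ with $\tilde f\ge c_0\phi$ on $\varrho=\varrho_0$. The function $\tilde f-c_0\phi$ vanishes at the edge. It cannot have a negative minimum in the interior, on the wall or on the shock. Hence $\tilde f\ge cc_0\varrho^\lambda$ with $\lambda<1$. This contradicts the Lipschitz continuity of $f$ and proves (i).

\subsection{Supersonic edges: proof of (iii)}
Let $\beta<\beta_s$ and $b>0$. By Appendix \ref{app}, there is a unique uniform attached state $\bm v_*$ near $\bar{\bm v}$ at the leading edge with $x_2>0$, and $v_{*2}<0$. In the half layer $x_2\ge0$, the regular pattern means the following.
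\begin{itemize}
\item Outside and on the Mach cone of $\bm v_*$, the flow is this uniform state, so $f=0$.
\item Inside that cone, $a>0$ up to the wall, the shock and the plane of symmetry, and $f$ is $C^2$ except at the corners.
\end{itemize}
Since $m<1$ and the edge is supersonic, the Mach cone crosses the layer along a sonic arc.

First rotate the axes about $\bm e_2$ so that the $x_3$-axis is the ridge of $\mathcal W_b$. Then $f$ satisfies the homogeneous Neumann condition on the wall. On the line of symmetry, $\partial_2f=-v_{*2}>0$. So $f$ has no maximum on that line. This includes its endpoints, where $f$ increases along the wall and along the shock respectively. By \eqref{obl}, Hopf's lemma and the strong maximum principle, $f<0$ in the interior of the subsonic region.

Next rotate the axes so that $\bm v_*=q_*\bm e_3$, and define $f$ in these coordinates; its sign is unchanged. The sonic arc is $|\xi|=R_*\doteq c_*/\sqrt{q_*^2-c_*^2}$. Let $\mathsf x=R_*-|\xi|$, and let $\mathsf y$ be the polar angle measured from an interior point of the arc. Put $\psi=-f$. Since $\Phi$ is $C^1$, we have $\psi=o(\mathsf x)$ and $\nabla\psi=o(1)$ as $\mathsf x\to0$.

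In the orthonormal polar frame, with $R=|\xi|$, the radial coefficient in \eqref{con} is
\[
c_*^2\Big(1-\frac{R^2}{R_*^2}\Big)+(\gamma+1)q_*R(1+R^2)\psi_{\mathsf x}+O(|\psi|+|\nabla\psi|^2).
\]
The mixed coefficient is $O(|\psi_{\mathsf y}|)$, and the angular one is $c_*^2+o(1)$.

Set $z=\mathsf x-R_*\mathsf y^2/8$. On the lens $\{z>0,\ \mathsf x<\mathsf x_0\}$ consider the barrier $\phi(z)$ defined by
\[
\phi(0)=0,\qquad \phi'(z)=\sigma_1(z+\sigma_2)^{3/4},\qquad 0<\sigma_1\le1,\quad 0<\sigma_2\le\mathsf x_0 .
\]
Suppose that $\psi-\phi$ has an interior minimum. At that point $\nabla\psi=\nabla\phi$ and $\nabla^2\psi\ge\nabla^2\phi$. Let $k=(\gamma+1)q_*R_*^2(1+R_*^2)/c_*^2$. Since $\mathsf y^2\le C\mathsf x_0$ on the lens, we get
\[
0=\frac{R_*}{c_*^2}a^{ij}\partial_{ij}\psi\ \ge\ \frac{R_*}{c_*^2}a^{ij}\partial_{ij}\phi\ \ge\ (1-o(1))(2\mathsf x+k\phi')\phi''-\Big(\frac54+o(1)\Big)\phi' .
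\]
Here $o(1)\to0$ as $\mathsf x_0\to0$, uniformly in $\sigma_1$ and $\sigma_2$. If $k\sigma_1\sigma_2^{3/4}\ge2\sigma_2$, then
\[
(2\mathsf x+k\phi')\phi''\ge2(z+\sigma_2)\phi''=\tfrac32\phi' ,
\]
which is a contradiction for small $\mathsf x_0$.

Fix such an $\mathsf x_0$. Choose $\sigma_1$ so small that $\phi\le\psi$ on the side $\mathsf x=\mathsf x_0$ for all $\sigma_2\le\mathsf x_0$. Then choose $\sigma_2$ so small that $k\sigma_1\sigma_2^{3/4}\ge2\sigma_2$. Since $\phi=0\le\psi$ on $z=0$, it follows that $\psi\ge\phi$ on the lens. Hence $\psi_{\mathsf x}(0,0)\ge\sigma_1\sigma_2^{3/4}>0$. This contradicts $\nabla\psi=0$ on the sonic arc and completes the proof of Theorem \ref{off}. \qed

\appendix
\section{The shock polar at a leading edge}\label{app}

Write $\bar{\bm v}=v_n\bm n+\bm v_T$, where $v_n=q\sin\chi$ and $\bm v_T=q\cos\chi\,(-\sin\chi,0,\cos\chi)$. Conservation of mass gives
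\[
\Lambda=v_n(\bar\rho-\bar\rho^-)/\bar\rho^-,\qquad \bar\rho\bar{\bm v}-\bar\rho^-\bar{\bm v}^-=(\bar\rho-\bar\rho^-)\bm v_T .
\]
The derivative of $\rho\bm v$ at $\bar{\bm v}$ is $\bar\rho G$. Therefore
\begin{equation}\label{Bvec}
\nabla_{\bm v}H=\bar\rho\Lambda\Big(G\bm n-\frac\nu{v_n}\bm v_T\Big)=\bar\rho\Lambda\cos\chi\,\big(1+\nu,\ 0,\ -(m^2+\nu)\cot\chi\big).
\end{equation}

The leading edge with $x_2>0$ has direction $\bm e=(-\tan\chi,\tan\chi\cot\beta,1)$. The component of $\bar{\bm v}$ normal to $\bm e$ is subsonic exactly when $\bm e$ lies inside the Mach cone. This means $\sin\beta>m$, that is, $\beta>\beta_s$.

A uniform state attached to this edge of $\mathcal W_b$ is determined by three equations: $H(\bar{\bm v}^-,\bm v_*)=0$, $(\bm v_*-\bar{\bm v}^-)\cdot\bm e=0$, and the slip condition. Differentiating them at $b=0$ gives
\[
\dot v_3=\frac{(1+\nu)\tan\chi}{m^2+\nu}\,\dot v_1,\qquad \dot v_2=-\frac{\tan\beta}{\tan^2\beta_d}\,\dot v_1,\qquad \Big(1-\frac{\tan^2\beta}{\tan^2\beta_d}\Big)\dot v_1=q .
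\]
The system is degenerate only at $\beta=\beta_d$, which is the detachment point of the polar in the plane normal to $\bm e$. Increasing $b$ reduces the deflection of the flow. It raises the downstream speed if $\beta<\beta_d$, which characterizes the weak branch, and lowers it if $\beta>\beta_d$. For $\beta<\beta_d$, the implicit function theorem gives a unique $\bm v_*$ near $\bar{\bm v}$, and $v_{*2}<0$ for small $b>0$.

\end{document}
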